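\documentclass[11pt,reqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The path of a particle surviving among mobile traps\\ in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
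\maketitle

\begin{abstract}
We determine the fluctuations of a one-dimensional simple random walk or Brownian motion conditioned, in the annealed sense, to avoid a Poisson system of mobile traps until time $t$. Athreya, Drewitz and Sun conjectured the exponent $1/3$, while the available upper bounds were $11/24$ on the lattice and $5/11$ in the continuum. We prove that the position at time $\theta t$, for $0<\theta<1$, is of order $t^{1/3}$ and that the maximal displacement is of order $(t\log t)^{1/3}$. The final position is of order $t^{1/4}(\log t)^{1/2}$, which confirms an exponent predicted in the physics literature and reveals a logarithmic correction. We make the particle immune and express its survival probability through the local time of fully reflected traps. Our main tool is a quantitative convexity estimate for this local time under time-dependent displacements of the boundary. The results also hold for elastic traps.
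\end{abstract}

\section{Introduction}\label{sect:intro}

This paper concerns a particle that diffuses on the line among a Poisson system of diffusing traps and is killed when it meets one of them. We ask how far the particle moves, given that it is still alive at a large time $t$.

If the traps are immobile, the particle survives by staying in an empty interval with length of order $t^{1/3}$, and the survival probability is $\exp\{-\Theta(t^{1/3})\}$; see \cite{Sch90}. If the traps move with unit variance and have density $\rho$, the survival probability is instead
\begin{equation}\label{eq:leading}
 \exp\bigl\{-(1+o(1))\rho\sqrt{8t/\pi}\bigr\};
\end{equation}
see \cite{BB02,DGRS12}. This is just the probability that no trap visits the origin. The motion of the particle enters only through lower order terms, which makes the conditioned path hard to locate. Athreya, Drewitz and Sun \cite{ADS17} showed that its maximal displacement lies between $ct^{1/3}$ and $t^{11/24+\varepsilon}$, and they conjectured that $1/3$ is the correct exponent. We prove this for hard traps and find the exact orders of magnitude. Writing $X$ for the conditioned path, they are
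\[
 |X_{t/2}|\asymp t^{1/3},\qquad \sup_{s\le t}|X_s|\asymp (t\log t)^{1/3},\qquad |X_t|\asymp t^{1/4}(\log t)^{1/2}.
\]

\subsection{The trapping model}

Our elastic traps use a killing mechanism from the epidemic model of Fausti and S{\o}jmark \cite{FS}. To describe when a tagged particle is killed at a moving boundary, they pass to an auxiliary system in which that particle is immune and the collisions are full reflections. Its conditional survival probability is then the exponential of a local time.

Here the moving boundary is the path of the particle itself. We let $X$ run forever and let every trap reflect off it. A Brownian trap with free trajectory $x+S$, where $x>0$, accumulates the local time
\begin{equation}\label{eq:skorokhod}
 \ell^x_t=\Bigl(\sup_{s\le t}(X_s-S_s)-x\Bigr)^+ ,
\end{equation}
normalised as in Skorokhod's lemma. Given all the trajectories, the particle survives with probability $\exp\{-\gamma\sum_x\ell^x_t\}$. A finite $\gamma$ gives \emph{elastic} traps, and $\gamma=\infty$ gives the classical \emph{hard} traps.

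Averaging over the traps produces a Gibbs weight $e^{-\rho F(X)}$, where $F$ is the excess expected local time caused by the motion of the boundary. For hard traps, this is the familiar formula in terms of the expected range of $S-X$ \cite{DGRS12,ADS17}. We exploit that \eqref{eq:skorokhod} is convex in the boundary, and most of our work goes into showing how strictly convex its expectation is.

\subsection{Connections to a resistor network}\label{sect:heuristics}

The following heuristic explains the three scales; it is not used in the proofs. The maximum in \eqref{eq:skorokhod} responds linearly to a small displacement $\varphi$ of the boundary, unless it is nearly attained at two different times $u<v$. The second variation of $F$ should therefore behave like
\begin{equation}\label{eq:form}
 \iint_{0<u<v<t}\frac{(\varphi(u)-\varphi(v))^2}{u^{1/2}(v-u)^{3/2}(t-v)^{1/2}}\di u\di v ,
\end{equation}
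which is the quadratic action of the perturbative analysis in \cite{BMB03,ABB05}. This is the energy of a resistor network on $[0,t]$, and variances correspond to effective resistances.

A window of length $h^2$ in the bulk has resistance about $t/h$ to the rest of the network. An excursion of height $h$ thus costs $h^3/t$. This gives $t^{1/3}$ at a fixed time and $(t\log t)^{1/3}$ for the maximum over all windows. Near either end of $[0,t]$, the form \eqref{eq:form} is scale invariant, and each dyadic scale has resistance about $\sqrt t$. These resistances are in series, so $X_t-X_0$ should have variance $\sqrt t\log t$.

The difficulty is that the typical value of $F(X)$ is of order $t^{1/3}$, whereas we need to detect energies of order one. We therefore never expand around the constant path. We compare two paths directly, by means of the Pr\'ekopa--Leindler inequality and its discrete counterpart.

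\subsection{Related literature}

The order $\sqrt t$ in \eqref{eq:leading} goes back to Bramson and Lebowitz \cite{BL91}. The constant was found by Bray and Blythe \cite{BB02}. Its justification rests on the Pascal principle that standing still is optimal \cite{MOBC03,DGRS12}.

The closest earlier works are \cite{ADS17}, described above, and \cite{Oz19}, where \"Oz treats Brownian motion among hard traps and lowers the upper exponent to $5/11$; see also the survey \cite{ADS19}. These are the best bounds known to us. Both papers compare the cost of a large displacement with a global lower bound on the survival probability, and so they only see costs above $t^{1/3}$. For the final position, the simulations of Mehra and Grassberger \cite{MG02} indicated an exponent below $1/3$. Anton, Blythe and Bray \cite{ABB05} predicted $1/4$ from an expansion for small diffusivity of the particle, together with the exponent $1/3$ for paths that return to their starting point.

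Several of our tools are borrowed. Deriving concentration from the Pr\'ekopa--Leindler inequality \cite{Pre73} is an idea of Maurey \cite{Mau91}, and the discrete inequality is due to Klartag and Lehec \cite{KL19,HKS21}. Lemma \ref{lem:borell} is a version of Borell's lemma \cite{Bor74}. Lemma \ref{lem:local} is in the spirit of a bound for random graph homomorphisms in \cite{BHM00}. Section \ref{sect:log} is an argument of Mermin--Wagner type; compare \cite{Pfi81}.

\subsection{Overview of the rest of the paper}

Section \ref{sect:results} states the results and identifies the conditioned law. Section \ref{sect:convex} collects the consequences of convexity alone. Section \ref{sect:key} proves the strict convexity estimate, Proposition \ref{prop:key}. We apply it to the maximal displacement in Section \ref{sect:max} and to the position at a fixed time in Section \ref{sect:fixed}. A barrier estimate is deferred to Appendix \ref{app}.

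\section{The conditioned path and its properties}\label{sect:results}

In this section, we specify the model, state Theorems \ref{thm:max} and \ref{thm:fixed}, and reduce them to statements about a Gibbs measure on paths.

\subsection{Assumptions and main results}

We treat the lattice and the continuum together. Giving the traps unit variance only fixes the unit of time.

\begin{assump}[Underlying inputs]\label{assump}
Fix $\rho,\kappa\in(0,\infty)$ and $\gamma\in(0,\infty]$, and suppose that one of the following holds.
\begin{itemize}
\item[(L)] $\Sp=\Z$, and $X$ and $S$ are continuous-time simple symmetric random walks from $0$ with total jump rates $\kappa$ and $1$.
\item[(B)] $\Sp=\R$, and $X$ and $S$ are Brownian motions from $0$ with variance parameters $\kappa$ and $1$.
\end{itemize}
The traps start from a Poisson process on $\Sp\setminus\{0\}$ with intensity $\rho$ times counting or Lebesgue measure, and each is driven by its own copy of $S$. We also take a standard exponential variable $\chi$. All these inputs are independent.
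\end{assump}

In case (B), the local time of a trap started at $x>0$ is \eqref{eq:skorokhod}. In case (L), we replace $x$ by $x-1$ in that formula, so that the reflected trap $x+S+\ell^x$ stays strictly to the right of $X$. Traps started at $x<0$ are treated symmetrically. The killing time is
\[
 \zeta:=\inf\Bigl\{t\ge0:\gamma\sum_{\text{traps}}\ell^x_t>\chi\Bigr\},\qquad \infty\cdot0:=0 .
\]
For $\gamma=\infty$, this is almost surely the first time that $X$ meets a trap. In that case, the conditioned law of $X$ does not change if we allow traps to start at the origin, as in \cite{ADS17}, or give them a positive radius, as in \cite{Oz19}. We write $\Prob$ for the joint law of all the inputs.

\begin{thm}[Maximal displacement]\label{thm:max}
Under Assumption \ref{assump}, there are $c,C\in(0,\infty)$ such that
\[
 \lim_{t\to\infty}\Prob\Bigl(c(t\log t)^{1/3}\le\sup_{s\le t}|X_s|\le C(t\log t)^{1/3}\Bigm|\zeta>t\Bigr)=1 .
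\]
\end{thm}

This is proved in Section \ref{sect:max}. The conjectured exponent is thus correct, although $t^{-1/3}\sup_{s\le t}|X_s|$ is not tight, in contrast to the case of immobile traps. The next result shows that the logarithm is absent at a fixed time in the bulk, and that the fluctuations shrink as the horizon approaches.

\begin{thm}[Position at a fixed time]\label{thm:fixed}
Let Assumption \ref{assump} hold, fix $\theta\in(0,1)$, and set
\[
 \sigma_t(s)^2:=\bigl(t(t-s)\bigr)^{1/3}+\sqrt t\log t .
\]
There are $c,C\in(0,\infty)$ such that, for all large $t$, all $s\in[\theta t,t]$ and all $x\ge0$,
\[
 \Prob\bigl(|X_s|\ge c\,\sigma_t(s)\mid\zeta>t\bigr)\ge c\qquad\text{and}\qquad
 \Prob\bigl(|X_s|> x\,\sigma_t(s)\mid\zeta>t\bigr)\le Ce^{-cx}.
\]
In particular, the conditional variances of $X_{\theta t}$ and $X_t$ are of exact orders $t^{2/3}$ and $\sqrt t\log t$.
\end{thm}

The proof occupies Section \ref{sect:fixed}.

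\begin{rmk}[Scope]
The bounds of \cite{ADS17} also cover longer jumps and soft traps that pass through the particle. Those traps differ from our elastic ones. Our convexity argument does not apply to these variants, and we make no claim about them.
\end{rmk}

\subsection{The path measure}

A \emph{path} is a function $f:[0,t]\to\Sp$ that is continuous in case (B) and is a right-continuous step function in case (L). We write $\osc_If=\sup_If-\inf_If$. Suprema and oscillations are over $[0,t]$ unless a set is indicated, and time intervals are always intersected with $[0,t]$. We use $P,E$ for the unconditioned law of $X$ and $\sP,\sE$ for that of $S$. Define
\[
 G(f):=\sE[\sup(S+f)-\sup S],\qquad F(f):=G(f)+G(-f),
\]
and
\[
 \di P_t:=Z_t^{-1}e^{-\rho F(X)}\di P,\qquad Z_t:=E\bigl[e^{-\rho F(X)}\bigr].
\]

\begin{prop}[Gibbs representation]\label{prop:gibbs}
The law of $(X_s)_{s\le t}$ given $\{\zeta>t\}$ has a density with respect to $P_t$ that lies in $[e^{-2\rho/\gamma},e^{2\rho/\gamma}]$. For $\gamma=\infty$, the two laws coincide.
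\end{prop}

\begin{proof}
Let $M=\sup(X-S)$. By the exponential formula for Poisson processes, the traps on the right contribute to $\Prob(\zeta>t\mid X)$ the factor
\[
 \exp\Bigl\{-\rho\,\sE\int_{(0,M]}(1-e^{-\gamma y})\di y\Bigr\},
\]
where $\mathrm{d}y$ is Lebesgue or counting measure. The integral lies in $[M-1/\gamma,M]$, and $\sE M=G(X)+\sE\sup S$. The traps on the left give the same factor with $-X$ in place of $X$.
\end{proof}

It therefore suffices to prove both theorems for $P_t$. We write $E_t$ and $\|\cdot\|_p$ for the expectation and the $L^p$ norm under $P_t$.

The integrand $\sup(S+f)+\sup(S-f)-2\sup S$ in $F(f)$ is non-negative. Moreover, $F$ is even, so $P_t$ is invariant under $X\mapsto-X$, and
\begin{equation}\label{eq:lip}
 |F(f+\varphi)-F(f)|\le\osc\varphi .
\end{equation}
Since $P(\sup|X|\le t^{1/3})\ge e^{-Ct^{1/3}}$, we have $Z_t\ge e^{-Ct^{1/3}}$, as in \cite{ADS17}. Hence
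\begin{equation}\label{eq:crude}
 P_t(F(X)\ge x)\le\exp\{Ct^{1/3}-\rho x\}.
\end{equation}

Throughout, $t$ is large. Constants $c,C\in(0,\infty)$ may depend on $\rho$ and $\kappa$ and may change between lines. We often use the following standard consequence of Donsker's theorem, and of its version for bridges, which we call the \emph{tube estimate}. On a time interval with length of order $r^2$, where $r\ge t^{1/4}$, the walk follows any fixed continuous profile on the spatial scale $r$, to any fixed relative precision, with probability at least $c$. The same holds for bridges, uniformly over endpoints at distance $O(r)$.

\section{Convexity of the path measure}\label{sect:convex}

In this section, we prove a two-set inequality for $P_t$ and two of its companions: exponential tails for seminorms and a diffusive bound on local oscillations.

\subsection{A two-set inequality}

For paths $f$ and $g$, let $f\sqcap g=\lfloor(f+g)/2\rfloor$ and $f\sqcup g=\lceil(f+g)/2\rceil$ in case (L). In case (B), both denote $(f+g)/2$. As $\lfloor m/2\rfloor+\lceil m/2\rceil=m$ for $m\in\Z$, we have in both cases
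\[
 \sup(S+f\sqcap g)+\sup(S+f\sqcup g)=\sup(2S+f+g).
\]
We define the \emph{convexity gain}
\begin{equation}\label{eq:V}
 \Delta(f,g):=\sE V,\qquad V:=\sup(S+f)+\sup(S+g)-\sup(2S+f+g)\ge0 .
\end{equation}
Since $-(f\sqcap g)=(-f)\sqcup(-g)$ and $\Delta(-f,-g)\ge0$, it follows that
\begin{equation}\label{eq:midconvex}
 F(f)+F(g)\ge F(f\sqcap g)+F(f\sqcup g)+\Delta(f,g).
\end{equation}

We use the following known result. If $\phi_1,\dots,\phi_4:\Sp^n\to[0,\infty)$ are measurable and satisfy $\phi_1(x)\phi_2(y)\le\phi_3(x\sqcap y)\phi_4(x\sqcup y)$ for all $x,y$, then
\begin{equation}\label{eq:PL}
 \int\phi_1\int\phi_2\le\int\phi_3\int\phi_4 .
\end{equation}
For counting measure on $\Z^n$, this is the Klartag--Lehec inequality \cite{KL19,HKS21}. For Lebesgue measure on $\R^n$, it follows from the Pr\'ekopa--Leindler inequality \cite{Pre73} and Cauchy--Schwarz.

\begin{prop}[Two-set inequality]\label{prop:twoset}
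Let $A$ and $B$ be measurable sets of paths, and let $D$ be an event that depends on finitely many times. If $f\sqcap g,f\sqcup g\in D$ and $\Delta(f,g)\ge\Lambda$ for all $f\in A$ and $g\in B$, then
\begin{equation}\label{eq:twoset}
 P_t(A)P_t(B)\le e^{-\rho\Lambda}P_t(D)^2 .
\end{equation}
Moreover, $E[e^{-\rho F(X+\varphi)}]\le Z_t$ for every path $\varphi$. Both statements also hold for $\rho=0$.
\end{prop}

\begin{proof}
Take increasing finite grids with dense union that contain $0$, $t$ and the times defining $D$. Define $F_n$ like $F$, with the suprema of $S\pm f$ restricted to the $n$th grid. Then $F_n\uparrow F$ and $F_n\ge-2\sE\sup S$, so $e^{-\rho F_n}\to e^{-\rho F}$ boundedly.

The restriction of $X$ to the grid has density $p(x)=\prod_iq_i(x_i-x_{i-1})$, where each $q_i$ is log-concave. In case (L), this holds because $q_i$ is the convolution of a Poisson law with its mirror image. At each step, the increments of $x\sqcap y$ and $x\sqcup y$ have the same sum as those of $x$ and $y$, and they are as close to each other as that sum permits. Hence $p(x)p(y)\le p(x\sqcap y)p(x\sqcup y)$.

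By Egorov's theorem and inner regularity, we may assume that $F_n\to F$ uniformly on $A\cup B$ and, in case (B), that $A$ and $B$ are compact. Their projections $A_n,B_n$ to the grid are then measurable. By \eqref{eq:midconvex} and $F\ge F_n$,
\[
 F_n(x)+F_n(y)\ge F_n(x\sqcap y)+F_n(x\sqcup y)+\Lambda-o(1)
\]
uniformly over $x\in A_n$ and $y\in B_n$. Apply \eqref{eq:PL} to the restrictions of $pe^{-\rho F_n}$ to $A_n$, $B_n$, $D$ and $D$, with the first multiplied by $e^{\rho\Lambda-o(1)}$. Letting $n\to\infty$ gives \eqref{eq:twoset}.

Similarly, $F_n(x+\varphi)+F_n(y-\varphi)\ge F_n(x\sqcap y)+F_n(x\sqcup y)$ gives $E[e^{-\rho F(X+\varphi)}]E[e^{-\rho F(X-\varphi)}]\le Z_t^2$. The two factors are equal by symmetry.
\end{proof}

\begin{lemma}\label{lem:borell}
Let $N(f)=\sup_ic_i|f(u_i)-f(v_i)|$ for countably many times $u_i,v_i$ and weights $c_i\in[0,1]$. If $m\ge1$ and $P_t(N>m)\le1/4$, then $P_t(N>xm)\le Ce^{-cx}$ for all $x\ge0$, with absolute constants.
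\end{lemma}

\begin{proof}
By monotone convergence, we may assume that there are finitely many indices. Rounding changes $N$ by at most $1/2$. So, if $N(f)>2y+2m$ and $N(g)\le m$, then $N(f\sqcap g)$ and $N(f\sqcup g)$ exceed $y$. For $\pi(y):=\frac43P_t(N>y)$, \eqref{eq:twoset} thus gives $\pi(2y+2m)\le\pi(y)^2$. As $\pi(m)\le1/3$, iteration yields $\pi((3\cdot2^k-2)m)\le3^{-2^k}$.
\end{proof}

\subsection{A diffusive bound}

\begin{lemma}\label{lem:local}
For every $p\ge1$ and every interval $I$, we have $\|\osc_IX\|_p\le C_p\sqrt{1+|I|}$.
\end{lemma}

\begin{proof}
First let $|I|\le1$. Write $X=X'+X''$, where $X''$ collects the increments in $I$. These two paths are independent under $P$, and $|F(X)-F(X')|\le\osc X''$ by \eqref{eq:lip}. Hence
\begin{equation}\label{eq:unit}
 E_t[(\osc_IX)^4]\le\frac{E[(\osc X'')^4e^{\rho\osc X''}]}{E[e^{-\rho\osc X''}]}\le C .
\end{equation}

Next, take $a<u<b$ on a grid as above. Under the weight $e^{-\rho F_n}$, the vector $y=(X_v-X_u)_v$ has density proportional to $e^{-\rho F_n(y)}\prod_iq_i(y_i-y_{i-1})$. This density satisfies the FKG lattice condition, because each $q_i$ is log-concave and $\max(y\vee y')+\max(y\wedge y')\le\max y+\max y'$. Increasing functions of $y$ are therefore positively correlated \cite{KR80}. Set $\xi=X_u-X_a$ and $\xi'=X_b-X_u$. Using symmetry and letting $n\to\infty$, we get $E_t[\xi^3\xi']\le0$ and $E_t[\xi\xi'^3]\le0$. Consequently,
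\[
 \|\xi+\xi'\|_4^4\le\|\xi\|_4^4+6\|\xi\|_4^2\|\xi'\|_4^2+\|\xi'\|_4^4\le\bigl(\|\xi\|_4^2+3\|\xi'\|_4^2\bigr)^2 .
\]
With \eqref{eq:unit}, induction gives $\|X_{a+k}-X_a\|_4^2\le Ck$ for integers $k\ge1$. For $|I|\le2^m$, dyadic chaining then yields
\[
 \|\osc_IX\|_4\le C\sum_{j=0}^m(2^{m-j}4^j)^{1/4}\le C2^{m/2}.
\]
Lemma \ref{lem:borell} extends this to all $p$.
\end{proof}

\section{Local time under a displacement of the boundary}\label{sect:key}

In this section, we show that $\Delta(f,g)$ can only be small if $f-g$ is nearly constant, in the sense of local maxima. The paths $f$ and $g$ are deterministic, and all randomness comes from $S$.

\subsection{Flat paths and the main estimate}

Let $e_h(v):=h+(hv)^{1/3}$ and $\bar s:=\min(s,t-s)$. We say that $f$ is \emph{$(s,h)$-flat} if
\[
 N_{s,h}(f):=\sup_{u\le t}\frac{|f(u)-f(s)|}{e_h(|u-s|)}\le1 .
\]
In line with Section \ref{sect:heuristics}, we also set
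\[
 \Res(s,h):=\frac{\sqrt{t\bar s}}{h}+\sqrt t\log t .
\]

\begin{prop}[Strict convexity of the expected local time]\label{prop:key}
For each $\varepsilon\in(0,1/2)$, there is $C_\varepsilon$ such that the following holds for large $t$. Let $s,s'\in[0,t]$ and $h,h'\in[t^{1/4},\sqrt t/8]$, and put $I=[s-\varepsilon h^2,s+\varepsilon h^2]$ and $I'=[s'-\varepsilon h'^2,s'+\varepsilon h'^2]$. If each of $f$ and $g$ is both $(s,h)$-flat and $(s',h')$-flat, then
\begin{multline*}
 \Bigl(f(s)-\sup_{I'}f\Bigr)+\Bigl(g(s')-\sup_Ig\Bigr)\\
 \le\varepsilon(h+h')+C_\varepsilon\log t+C_\varepsilon\sqrt{\Delta(f,g)\bigl(\Res(s,h)+\Res(s',h')\bigr)} .
\end{multline*}
\end{prop}

We give the proof in Section \ref{sect:keyproof}. Flatness is useful because a barrier that grows like $v^{1/3}$ changes persistence probabilities only by constant factors. The next lemma, proved in Appendix \ref{app}, makes this precise.

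\begin{lemma}\label{lem:barrier}
There is $K_0\ge2$ such that, for all $h\ge1$, $x\ge K_0h$ and $T>0$,
\[
 c\min\Bigl(1,\frac x{\sqrt T}\Bigr)\le\sP\bigl(S_v\le x-e_h(v)\ \forall v\le T\bigr)\le\sP\bigl(S_v\le x+e_h(v)\ \forall v\le T\bigr)\le\frac{Cx}{\sqrt T}.
\]
\end{lemma}

It has the following consequence for local changes of the boundary.

\begin{lemma}\label{lem:nearmax}
Let $f$ be $(s,h)$-flat with $h\ge1$, and let $J=[s-l,s+l]$ with $0<l\le\min(h^2,\bar s/2)$. Then, for $x\ge0$,
\begin{equation}\label{eq:nearmax}
 \sP\Bigl(\sup_J(S+f)\ge\sup(S+f)-x\Bigr)\le\frac{C(h+x)^2}{\sqrt{t\bar s}} .
\end{equation}
If $f'=f$ off $J$ and $|f'-f|\le x$, then $F(f')\le F(f)+Cx(h+x)^2/\sqrt{t\bar s}$.
\end{lemma}

\begin{proof}
Condition on the increments of $S$ in $J$. On the event in \eqref{eq:nearmax}, the two independent walks that leave $J$ forwards and backwards stay below the barrier $\osc_JS+x+Ch+e_h(v)$. Their durations are at least $(t-s)/2$ and $s/2$. Lemma \ref{lem:barrier} and $\sE[(\osc_JS)^2]\le Ch^2$ give \eqref{eq:nearmax}. The difference $\sup(S+f')-\sup(S+f)$ is at most $x$ on this event and non-positive off it. The same applies to $-f$.
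\end{proof}

\subsection{Ties between two maxima}

A \emph{left block} is a time $a$ together with an event $\cL$ of positive probability that is determined by the increments of $S$ on $[0,a]$. A \emph{right block} is a time $b$ together with such an event $\cR$ for $[b,t]$. We write
\[
 L^f=\sup_{[0,a]}(S-S_a+f),\qquad R^f=\sup_{[b,t]}(S-S_b+f).
\]
Given $f$ and $g$, we assign to the blocks the \emph{potentials}
\[
 m(\cL):=\sE[L^f-L^g\mid\cL],\qquad m(\cR):=\sE[R^f-R^g\mid\cR].
\]
The next lemma joins two blocks by a conductance.

\begin{lemma}\label{lem:tie}
Fix $K\ge1$. Let $r\ge t^{1/4}$ and $r^2/2\le b-a\le64r^2$. Suppose that, on $\cL\cap\cR$,
\begin{equation}\label{eq:tiehyp}
 \min(L^\varphi,R^\varphi)\ge r+\sup_{[a,b]}\varphi\quad\text{and}\quad|L^\varphi-R^\varphi|\le Kr\qquad\text{for }\varphi\in\{f,g\}.
\end{equation}
Put $y=S_b-S_a$ and $\Gamma=\{|y|\le Kr,\ \sup_{[a,b]}(S-S_a)\le y^++r\}$. Then $V$ from \eqref{eq:V} satisfies
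\[
 \sE[V;\cL\cap\cR\cap\Gamma]\ge\frac{c_K}r\,\sP(\cL)\sP(\cR)\,\bigl(|m(\cL)-m(\cR)|-1\bigr)_+^2 .
\]
\end{lemma}

\begin{proof}
Work on $\cL\cap\cR\cap\Gamma$. On $[a,b]$, the function $2(S-S_a)+f+g$ is at most $L^f+L^g$ if $y\le0$, and at most $R^f+R^g+2y$ if $y>0$. Hence
\begin{align*}
 V&\ge\max(L^f,R^f+y)+\max(L^g,R^g+y)-\max(L^f+L^g,R^f+R^g+2y)\\
 &=(y-y_f)^++(y-y_g)^+-(2y-y_f-y_g)^+,
\end{align*}
where $y_\varphi:=L^\varphi-R^\varphi\in[-Kr,Kr]$. As a function of $y$, this is a tent with slopes $\pm1$ over the interval between $y_f$ and $y_g$. With $d=|y_f-y_g|$, its integral is $d^2/4$, and in case (L) its sum over $\Z$ is $\lfloor d^2/4\rfloor$. Both are at least $(d-1)_+^2/4$.

The increments on $[0,a]$, $[a,b]$ and $[b,t]$ are independent. Let $q$ be the density or mass function of $y$. By the reflection principle, the law of $y$ restricted to $\Gamma$ has density at least $q(y)-q(|y|+2\lfloor r\rfloor)$ on $[-Kr,Kr]$. By the local central limit theorem, this is at least $c_K/r$. Thus
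\[
 \sE[V;\cL\cap\cR\cap\Gamma]\ge\frac{c_K}r\,\sE\bigl[(|y_f-y_g|-1)_+^2;\cL\cap\cR\bigr].
\]
Since $\sE[y_f-y_g\mid\cL\cap\cR]=m(\cL)-m(\cR)$, Jensen's inequality finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sect:keyproof}

We build a chain of blocks that starts at $s$, passes through all larger dyadic scales, and ends at a block that does not depend on $(s,h)$. Suppose first that $s\le t/2$. Let $r_k=2^kh$, and choose $n\ge1$ with $\sqrt t/8<r_n\le\sqrt t/4$. For $\varphi\in\{f,g\}$, flatness gives $|\varphi-\varphi(s)|\le\sqrt t$ everywhere, and
\begin{equation}\label{eq:five}
 |\varphi(u)-\varphi(s)|\le5r\qquad\text{whenever }r\ge h\text{ and }|u-s|\le64r^2 .
\end{equation}

\medskip\noindent\textbf{Step 1 (the blocks).}
For $0\le k\le n$ and $r=r_k$, the left block $\cL_k$ has $a=s+r^2$ and requires
\[
 \sup_{[s,a]}|S-S_s|\le20r,\quad\sup_{[s,a]}S\ge S_s+15r,\quad S_a\le S_s,\quad S_{s-v}-S_s\le K_0r-e_r(v)\ \ \forall v\le s .
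\]
For $0\le k<n$ and $r=r_k$, the right block $\cR_k$ has $b=s+8r^2$. With $b'=b+r^2<t$, it requires
\[
 \sup_{[b,b']}|S-S_b|\le20r,\quad\sup_{[b,b']}S\ge S_b+15r,\quad S_{b'+v}-S_{b'}\le K_0r-e_r(v)\ \ \forall v\le t-b' .
\]
The tube estimate and Lemma \ref{lem:barrier} give
\begin{equation}\label{eq:blockprob}
 \sP(\cL_k)\ge c\min(1,r_k/\sqrt s),\qquad\sP(\cR_k)\ge c\,r_k/\sqrt t .
\end{equation}
By flatness, $L^\varphi-\varphi(s)\in[10r_k,Cr_k]$ on $\cL_k$ and $R^\varphi-\varphi(s)\in[10r_k,Cr_k]$ on $\cR_k$.

The initial block $\cL_\circ$ has $a=s+h^2$ and forces a peak at $s$. It requires $S_s-S_a\in[10h,11h]$ and
\[
 S_u-S_s\le\varepsilon h\ \text{ for }u\in I,\qquad S_u-S_s\le-e_h(|u-s|)\ \text{ for }u\in[0,a]\setminus I .
\]
To bound its probability, use the tube estimate within distance $h^2$ of $s$, asking also that $S_{s-h^2}-S_s\le-(K_0+1)h$ if $s>h^2$. Then use Lemma \ref{lem:barrier} further to the left. This gives $\sP(\cL_\circ)\ge c_\varepsilon\min(1,h/\sqrt s)$. On $\cL_\circ$, flatness yields
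\[
 \varphi(s)\le L^\varphi-(S_s-S_a)\le\sup_I\varphi+\varepsilon h .
\]
In particular, $L^\varphi-\varphi(s)\in[10h,14h]$ there, and $m_s:=m(\cL_\circ)$ satisfies
\begin{equation}\label{eq:ms}
 f(s)-\sup_Ig-\varepsilon h\le m_s\le\sup_If-g(s)+\varepsilon h .
\end{equation}

Finally, the reference block $\cR_*$ has $b=3t/4$ and requires $\sup_{[b,t]}(S-S_b)\in[10\sqrt t,11\sqrt t]$. The block $\cL_*$, with $a=t/4$, is its mirror image in time. Both have probability at least $c$.

\medskip\noindent\textbf{Step 2 (the links).}
Consider the chain
\[
 \cL_\circ,\ \cR_0,\ \cL_1,\ \cR_1,\ \dots,\ \cR_{n-1},\ \cL_n,\ \cR_* .
\]
Apply Lemma \ref{lem:tie} to each consecutive pair, with $r=r_k$ for the two links at $\cR_k$ and $r=r_n$ for the last link. The gaps $b-a$ equal $7r^2$ or $4r^2$, except for the last, which lies in $[3r^2,48r^2]$. Hypothesis \eqref{eq:tiehyp} holds with an absolute constant $K$, by \eqref{eq:five} and Step 1. By \eqref{eq:blockprob}, a link at scale $r$ has conductance
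\[
 \frac{c_K}{r}\sP(\cL)\sP(\cR)\ge c_\varepsilon\min(1,r/\sqrt s)/\sqrt t .
\]
The reciprocals of the conductances thus sum to at most
\[
 C_\varepsilon\sqrt t\sum_{k=0}^n\Bigl(1+\frac{\sqrt s}{r_k}\Bigr)\le C_\varepsilon\Res(s,h).
\]

On the event $\cL\cap\cR\cap\Gamma$ of a link at scale $r$, other than the first link, we have $15r\le\sup S-S_s\le Cr$. Each trajectory of $S$ therefore belongs to a bounded number of these events. As $V\ge0$, the left-hand sides in Lemma \ref{lem:tie} sum to at most $C\Delta(f,g)$. There are $O(\log t)$ links, so Cauchy--Schwarz gives
\begin{equation}\label{eq:chain}
 |m_s-m(\cR_*)|\le C\log t+C_\varepsilon\sqrt{\Delta(f,g)\Res(s,h)} .
\end{equation}

\medskip\noindent\textbf{Step 3 (conclusion).}
If $s>t/2$, the mirror image of this construction yields a number $m_s$ that satisfies \eqref{eq:ms}, and also \eqref{eq:chain} with $\cL_*$ in place of $\cR_*$. Since $\osc\varphi\le2\sqrt t$, Lemma \ref{lem:tie} applies to $(\cL_*,\cR_*)$ with $r=\sqrt t$. It gives $|m(\cL_*)-m(\cR_*)|\le1+C(\Delta(f,g)\sqrt t)^{1/2}$. So \eqref{eq:chain} holds for every $s$.

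We use \eqref{eq:chain} for both $(s,h)$ and $(s',h')$ to bound $m_s-m_{s'}$ from above. By \eqref{eq:ms},
\[
 m_s-m_{s'}\ge\Bigl(f(s)-\sup_{I'}f\Bigr)+\Bigl(g(s')-\sup_Ig\Bigr)-\varepsilon(h+h'),
\]
and the proposition follows.\qed

\section{The maximal displacement}\label{sect:max}

In this section, we prove Theorem \ref{thm:max}. Proposition \ref{prop:key} will show that the local maxima of $X$ are nearly level, and likewise the local minima. We first show that these two levels cannot be far apart.

\subsection{The cost of widespread oscillation}

\begin{lemma}\label{lem:width}
Let $H\in[t^{1/4},\sqrt t/8]$, and let $s_1,\dots,s_k\in[t/4,3t/4]$ be more than $H^2$ apart. If $f$ has oscillation at least $H/5$ on each $[s_i-H^2/2,s_i+H^2/2]$, then $F(f)\ge ckH^3/t$.
\end{lemma}

\begin{proof}
Let $A_i$ be the event that $|S-S_{s_i}|\le H/40$ within distance $H^2/2$ of $s_i$, that $S-S_{s_i}\le H/40$ within distance $H^2$, and that $S<S_{s_i}$ elsewhere. These events are disjoint. By the tube estimate and the reflection principle, $\sP(A_i)\ge c(H/\sqrt t)^2$. On $A_i$, the non-negative integrand in $F(f)$ is at least $H/5-4H/40=H/10$.
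\end{proof}

\subsection{Proof of Theorem \ref{thm:max}}

\begin{proof}[Proof of the upper bound]
Let $\Omega_H=\{\osc X\le H\}$. If $\osc f>\sqrt t/8$, then the integrand in $F(f)$ is at least $\sqrt t/16$ on $\{\sup|S|\le\sqrt t/64\}$. So $F(f)\ge c\sqrt t$, and \eqref{eq:crude} gives $P_t(\Omega_{\sqrt t/8})\to1$. We claim that there is $K$ such that, for large $t$ and $(Kt\log t)^{1/3}\le H\le\sqrt t/8$,
\begin{equation}\label{eq:halving}
 P_t(\Omega_H)\ge7/8\qquad\text{implies}\qquad P_t(\Omega_H\setminus\Omega_{H/2})\le1/t .
\end{equation}
Applying this $O(\log t)$ times proves the upper bound.

Paths in $\Omega_H$ are $(s,H)$-flat for every $s$. Write $I_s=[s-\varepsilon H^2,s+\varepsilon H^2]$. By Lemma \ref{lem:local}, we can fix $\varepsilon\le1/64$ such that $P_t(\osc_{I_s}X>H/32)\le1/8$. For integers $s,s'\in[0,t]$, let
\[
 A=\Omega_H\cap\Bigl\{X_s-\sup_{I_{s'}}X\ge H/8\Bigr\},\qquad B=\Omega_H\cap\{X_{s'}\ge X_s,\ \osc_{I_s}X\le H/32\}.
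\]
By symmetry, $P_t(B)\ge1/4$. For $f\in A$ and $g\in B$, the left-hand side in Proposition \ref{prop:key}, with $h=h'=H$, is at least $3H/32$. Therefore
\[
 \Delta(f,g)\ge\frac{cH^2}{t/H+\sqrt t\log t}\ge c'K\log t
\]
for large $t$, with $c'$ independent of $K$. For $K$ large, Proposition \ref{prop:twoset} gives $P_t(A)\le t^{-4}$.

We discard these events, and their images under $X\mapsto-X$, for all integers $s,s'$. We also discard the event that $\osc_{[j,j+1]}X>H/64$ for some integer $j$, using Lemma \ref{lem:local} with $p=12$. In total, this removes probability $O(t^{-2})$. On what remains of $\Omega_H\setminus\Omega_{H/2}$, every integer $s'\in[0,t]$ satisfies
\[
 \osc_{I_{s'}}X\ge\osc X-2\Bigl(\frac H8+\frac H{64}\Bigr)\ge\frac H5 .
\]
Lemma \ref{lem:width}, with $k\ge ct/H^2$, then gives $F(X)\ge cH$. Since $H/t^{1/3}\to\infty$, \eqref{eq:crude} bounds the probability of this by $e^{-t^{1/3}}$. This proves \eqref{eq:halving}.
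\end{proof}

\begin{proof}[Proof of the lower bound]
Let $H=(\delta t\log t)^{1/3}$ and $A=\{\sup|X|\le H\}$. Choose $k\ge ct/H^2$ disjoint open intervals $J_i\subset[t/4,3t/4]$ of length $H^2$. The events
\[
 A_i=\Bigl\{|X|\le H\text{ off }J_i,\ \ H<\sup_{J_i}|X|\le3H\Bigr\}
\]
are disjoint. If $f\in A$ and $f'\in A_i$ agree off $J_i$, then $F(f')\le F(f)+CH^3/t$ by Lemma \ref{lem:nearmax}.

Now condition under $P$ on the path off $J_i$. If that path is bounded by $H$, the tube estimate shows that the bridge on $J_i$ realises $A_i$ with probability at least $c$. Hence $P_t(A_i)\ge ct^{-C\delta}P_t(A)$, with constants independent of $\delta$. Summing over $i$ gives
\[
 P_t(A)\le Ct^{C\delta}H^2/t,
\]
which tends to zero if $\delta$ is small.
\end{proof}

\section{The position at a fixed time}\label{sect:fixed}

In this section, we prove Theorem \ref{thm:fixed}. The upper bound comes from a second bootstrap, in which the scale depends on the distance to the ends of $[0,t]$. The two terms of $\sigma_t(s)$ are then bounded from below separately.

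\subsection{The upper bound}

For $z\ge t$, define
\[
 w_z(s)^2:=(z\bar s)^{1/3}+\sqrt z\log t,\qquad w(s):=w_t(s).
\]
For $s\in[\theta t,t]$, the ratio $w(s)/\sigma_t(s)$ is bounded above and below in terms of $\theta$, and $w(0)\le w(s)$. The upper bound in Theorem \ref{thm:fixed} is thus the case $s'=0$ of the next result.

\begin{prop}[Flatness of the conditioned path]\label{prop:flat}
For all $s,s'\in[0,t]$ and $x\ge0$,
\[
 P_t\bigl(|X_s-X_{s'}|>x(w(s)+w(s'))\bigr)\le Ce^{-cx}\quad\text{and}\quad P_t\bigl(N_{s,w(s)}(X)>x\bigr)\le Ce^{-cx}.
\]
\end{prop}

\begin{proof}
Let $\mathcal H(z)$ be the statement that $P_t(X\text{ is }(s,w_z(s))\text{-flat})\ge99/100$ for every $s$. Theorem \ref{thm:max} gives $\mathcal H(t^{3/2})$, because $w_z\ge z^{1/4}$. We show that $\mathcal H(z)$ implies $\mathcal H(z/2)$ whenever $Kt\le z\le t^{3/2}$, for a large constant $K$. In this range, $h=w_z(s)$ lies in $[t^{1/4},\sqrt t/8]$. Since $\sqrt{z\bar s}\le h^3$, it also satisfies
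\begin{equation}\label{eq:ressmall}
 \Res(s,h)\le2\sqrt{t/z}\,h^2\le2K^{-1/2}h^2 .
\end{equation}

\medskip\noindent\textbf{Step 1.}
Fix $\delta\in(0,1)$, and let $h=w_z(s)$ and $h'=w_z(s')$. By Lemma \ref{lem:local}, we can choose $\varepsilon=\varepsilon(\delta)\le\delta/4$ so that each of the events $\{\osc_IX\le\delta h/4\}$ and $\{\osc_{I'}X\le\delta h'/4\}$ has probability at least $99/100$. Here $I$ and $I'$ are as in Proposition \ref{prop:key}.

Let $A$ be the event that both of these hold, that $X$ is $(s,h)$-flat and $(s',h')$-flat, and that $X_s-X_{s'}>\delta(h+h')$. For $f\in A$ and $g\in-A$, the left-hand side in Proposition \ref{prop:key} is at least $\frac74\delta(h+h')$. With \eqref{eq:ressmall}, this forces $\Delta(f,g)\ge c_\delta\sqrt K$. By Proposition \ref{prop:twoset}, $P_t(A)^2\le e^{-\rho c_\delta\sqrt K}$. For $K=K(\delta)$ large, we conclude that
\begin{equation}\label{eq:pointwise}
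 P_t\bigl(|X_s-X_{s'}|>\delta(w_z(s)+w_z(s'))\bigr)\le\frac4{100}+2P_t(A)\le\frac14 .
\end{equation}
Lemma \ref{lem:borell} now gives $\|X_s-X_{s'}\|_{12}\le C\delta(w_z(s)+w_z(s'))$, with $C$ independent of $\delta$.

\medskip\noindent\textbf{Step 2.}
Fix $s$ and $h=w_z(s)$. As $z\le h^4$, we have
\[
 w_z(u)\le h+(z|u-s|)^{1/6}\le2h(1+|u-s|/h^2)^{1/6}.
\]
Let $J_i=\{u:i\delta^2h^2\le|u-s|\le(i+1)\delta^2h^2\}$ for $i\ge0$. By Step 1 and Lemma \ref{lem:local},
\[
 \Bigl\|\sup_{J_i}|X-X_s|\Bigr\|_{12}\le C\delta h(1+i\delta^2)^{1/6}.
\]
On $J_i$, we also have $e_h(|u-s|)\ge h(1+i\delta^2)^{1/3}$. Therefore
\[
 E_t\bigl[N_{s,h}(X)^{12}\bigr]\le C\delta^{12}\sum_{i\ge0}(1+i\delta^2)^{-2}\le C\delta^{10}.
\]
Fix $\delta$ so small that $P_t(N_{s,h}(X)>1/2)\le1/100$. This fixes $K$. Since $w_{z/2}\ge w_z/2$ and $e_{h/2}\ge e_h/2$, we obtain $\mathcal H(z/2)$.

\medskip
By iteration, $\mathcal H(z)$ and \eqref{eq:pointwise} hold for some $z\in[Kt,2Kt)$. For this $z$, we have $w_z\le Cw$, so both claims follow from Lemma \ref{lem:borell}.
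\end{proof}

\subsection{The lower bound away from the horizon}

\begin{lemma}\label{lem:bulk}
If $(t\bar s)^{1/3}\ge\sqrt t\log t$, then $P_t(|X_s|\ge w(s))\ge c$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:flat}, there is $K\ge1$ such that $X$ is $(s,h)$-flat with probability at least $1/2$, where $h=Kw(s)$. The hypothesis gives $h^3\le C\sqrt{t\bar s}$ and, for large $t$, $h^2\le\bar s/2$.

Let $J=(s-h^2,s+h^2)$, and condition under $P$ on the path off $J$. Suppose that it has an $(s,h)$-flat extension $f$. Then the endpoints of the bridge on $J$ differ by at most $4h$. With probability at least $c$, the bridge produces a path $f'$ with $|f'(s)|\ge h$ and $|f'-f(s-h^2)|\le10h$ on $J$. For every such $f'$ and every flat extension $f$, Lemma \ref{lem:nearmax} gives $F(f')\le F(f)+C$. Hence $P_t(|X_s|\ge h)\ge cP_t(X\text{ is }(s,h)\text{-flat})$.
\end{proof}

\subsection{The logarithmic lower bound}\label{sect:log}

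We shall displace the path by a small amount on each of about $\log t$ scales near time zero, at a bounded total cost in entropy. This requires an upper bound on the probability of near ties.

\begin{lemma}\label{lem:anti}
Let $f$ be $(u,h)$-flat, with $u\le t/2$ and $h\ge1$. Put $Y=S+f$ and $R=\sup_{[u,t]}(Y-Y_u)$. If $y\ge1$ and $x\ge8K_0h+y$, then $\sP(x\le R\le x+y)\le Cy/\sqrt t$.
\end{lemma}

\begin{proof}
The function $\Phi(x)=\sP(R\le x)$ is log-concave on $\Sp$. To see this, apply \eqref{eq:twoset} with $\rho=0$ and $\kappa=1$ to $\{R\le x-x'\}$ and $\{R\le x+x'\}$, and let $D$ decrease to $\{R\le x\}$. By Lemma \ref{lem:barrier}, $\Phi(x)$ is comparable to $\min(1,x/\sqrt t)$ for $x\ge K_0h$. Choose points $x_1\in[x/4,x/3]$, $x_2\in[x-2,x)$ and $x_3\in[x+y,x+y+1]$ in $\Sp$. Then
\[
 \Phi(x_3)-\Phi(x_2)\le\Phi(x_3)\log\frac{\Phi(x_3)}{\Phi(x_2)}\le\Phi(x_3)\,\frac{x_3-x_2}{x_2-x_1}\log\frac{\Phi(x_2)}{\Phi(x_1)}\le\frac{Cx}{\sqrt t}\cdot\frac yx .\qedhere
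\]
\end{proof}

Let $u_k=4^kt^{2/3}$ for $k=1,\dots,n$, where $n\asymp\log t$ is maximal with $u_n\le t^{3/4}$. Put
\[
 v_k=u_k+\sqrt t,\qquad J=\bigcup_{k=1}^n[u_k,v_k],\qquad\eta=\frac{t^{1/4}}{\sqrt{\log t}},\qquad\lambda=\frac\eta{\sqrt t}.
\]
In case (B), let $\psi(u)=\lambda|J\cap[0,u]|$. In case (L), let $\psi$ be the counting function of an independent Poisson process with rate $\lambda$ on $J$. Below, $E_t$ also averages over $\psi$.

\begin{lemma}\label{lem:shift}
We have $E_t[F(X+\psi)-F(X)]\le C$.
\end{lemma}

\begin{proof}
Put $Y=S+X$. By the symmetry of $P_t$, the expectation equals $E_t\sE W$, where
\[
 W=\sup(Y+\psi)+\sup(Y-\psi)-2\sup Y .
\]
If $Y$ attains its maximum at $\tau$, then $W\le2\sup_u\bigl(|\psi(u)-\psi(\tau)|-(Y_\tau-Y_u)\bigr)$. Suppose that the last expression is positive at $u$. Let $j\le k$ index the first and last of the intervals $[u_i,v_i]$ that meet the closed interval between $u$ and $\tau$. Then $|\psi(u)-\psi(\tau)|\le x_{jk}:=1+\psi(v_k)-\psi(u_j)$, and the event
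\[
 A_{jk}=\Bigl\{\min\Bigl(\sup_{[0,v_j]}Y,\ \sup_{[u_k,t]}Y\Bigr)\ge\sup Y-x_{jk}\Bigr\}
\]
occurs. Thus $\sE W\le2\sum_{j\le k}x_{jk}\sP(A_{jk})$.

Let $h_k=w(u_k)\max(1,N_{u_k,w(u_k)}(X))^3$, so that $X$ is $(u_k,h_k)$-flat. Fix $j\le k$ and write $x=x_{jk}$. By \eqref{eq:nearmax}, the event
\[
 B=\Bigl\{\sup_{[u_k,v_k]}Y\ge\sup Y-8K_0h_k-4x\Bigr\}
\]
has probability at most $C(h_k+x)^2/\sqrt{tu_k}$. Put $L=\sup_{[0,v_j\wedge u_k]}(Y-Y_{u_k})$ and $R=\sup_{[u_k,t]}(Y-Y_{u_k})$. On $A_{jk}\setminus B$, we have
\[
 \sup_{[0,u_k]}(Y-Y_{u_k})\le L+x,\qquad L\ge8K_0h_k+3x,\qquad|R-L|\le x .
\]
The first two conditions involve only the increments of $S$ before $u_k$. Given these increments, and on the second condition, Lemma \ref{lem:anti} bounds the probability of the third by $Cx/\sqrt t$.

If $j<k$, the first condition and $(u_j,h_j)$-flatness force
\[
 S_{v_j+v}-S_{v_j}\le\osc_{[0,v_j]}S+x+C(h_j+\sqrt{u_j})+e_{h_j}(v)\qquad\text{for all }v\le u_k/2 .
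\]
By Lemma \ref{lem:barrier}, the first condition therefore has probability at most $C(\sqrt{u_j}+h_j+x)/\sqrt{u_k}$. This bound is trivially true for $j=k$. Altogether,
\[
 \sP(A_{jk})\le\frac{Cx_{jk}}{\sqrt t}\cdot\frac{\sqrt{u_j}+h_j+x_{jk}}{\sqrt{u_k}}+\frac{C(h_k+x_{jk})^2}{\sqrt{tu_k}} .
\]

By Proposition \ref{prop:flat}, $\|h_k\|_3\le C(tu_k)^{1/6}$, where $t^{5/18}\le(tu_k)^{1/6}\le t^{7/24}\le\sqrt{u_1}$. Moreover, $\|x_{jk}\|_3\le C(k-j+1)\eta=o(t^{5/18})$. H\"older's inequality now gives
\[
 E_t\sE W\le C\sum_{j\le k}\Bigl(\frac{(k-j+1)^2\eta^2}{2^{k-j}\sqrt t}+\frac{n\eta}{t^{5/18}}\Bigr)\le\frac{Cn\eta^2}{\sqrt t}+\frac{Cn^3\eta}{t^{5/18}}\le C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
In view of Proposition \ref{prop:flat} and Lemma \ref{lem:bulk}, it remains to show that $P_t(|X_s|>n\eta/4)\ge c$ for $s\ge\theta t$. Indeed, $n\eta\asymp t^{1/4}\sqrt{\log t}$.

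Let $Q$ be the law of $X+\psi$ when $X$ has law $P_t$. Let $\mathcal E$ be the density, with respect to $P$, of the law of $X+\psi$ when $X$ has law $P$. We claim that the relative entropy satisfies
\begin{equation}\label{eq:entropy}
 \mathrm{Ent}(Q\,|\,P_t)\le\rho E_t[F(X+\psi)-F(X)]+E_t[\log\mathcal E(X+\psi)].
\end{equation}
To see this, write $X'=X+\psi$, and let $\mathcal K(X',\mathrm{d}\psi)$ be the conditional law of $\psi$ given $X'$ when $X$ has law $P$. When $X$ has law $P_t$, the pair $(X',\psi)$ has density $\mathcal E(X')e^{\rho(F(X')-F(X'-\psi))}$ with respect to $P_t(\mathrm{d}X')\mathcal K(X',\mathrm{d}\psi)$. Relative entropy decreases on passing to marginals, which gives \eqref{eq:entropy}.

In case (B), the Cameron--Martin formula and the symmetry of $P_t$ show that the last term in \eqref{eq:entropy} equals $\lambda^2|J|/(2\kappa)$. In case (L), we have $\mathcal E(f)=(1+2\lambda/\kappa)^{U(f)}e^{-\lambda|J|}$, where $U(f)$ counts the upward jumps of $f$ in $J$. By the Mecke formula and the second part of Proposition \ref{prop:twoset},
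\[
 E_tU(X)=\frac\kappa2\int_JZ_t^{-1}E\bigl[e^{-\rho F(X+\mathbf 1_{[u,t]})}\bigr]\di u\le\frac{\kappa|J|}2 .
\]
So the last term in \eqref{eq:entropy} is at most
\[
 \frac{2\lambda}\kappa\Bigl(\frac\kappa2+\lambda\Bigr)|J|-\lambda|J|=\frac{2\lambda^2|J|}\kappa .
\]
Since $\lambda^2|J|=n\eta^2/\sqrt t\le C$, Lemma \ref{lem:shift} gives $\mathrm{Ent}(Q\,|\,P_t)\le C$ in both cases.

Let $A=\{|X_s|>n\eta/4\}$. For large $t$, we have $s\ge v_n$, so $\psi(s)>n\eta/2$ with probability $1-o(1)$. Hence $Q(A)\ge1-P_t(A)-o(1)$. On the other hand, the entropy inequality gives
\[
 Q(A)\log\frac1{P_t(A)}\le\mathrm{Ent}(Q\,|\,P_t)+\log2\le C .
\]
Together, these bounds keep $P_t(A)$ away from zero. Proposition \ref{prop:gibbs} transfers the result to every $\gamma\in(0,\infty]$.
\end{proof}

\appendix
\section{Persistence below a curved barrier}\label{app}

Estimates like Lemma \ref{lem:barrier} are classical \cite{Uch80,Nov81}. As we need uniformity in $h$ and $x$ for both kinds of walk, we give a proof by Novikov's martingale method. Write $\beta(v)=(hv)^{1/3}$.

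\begin{proof}[Proof of the upper bound]
Since $x+e_h\le e_{2x}$, it suffices to show that $\pi(T):=\sP(\tau>T)\le Ch/\sqrt T$ for all $h\ge1$, where $\tau=\inf\{v:S_v>e_h(v)\}$. Both $S_T^-$ and $\mathbf 1_{\{\tau>T\}}$ are decreasing in the increments of $S$, and the overshoot at $\tau$ is at most $1$. For $T\ge1$, Harris' inequality and optional stopping thus give
\[
 c\sqrt T\,\pi(T)\le\sE[e_h(T)-S_T;\tau>T]\le1+\sE[e_h(\tau\wedge T)]=1+h+\int_0^T\beta'(v)\pi(v)\di v .
\]
Let $M=\sup_{v\le T}\sqrt v\,\pi(v)$, which is finite. Splitting the integral at $Kh^2$ bounds it by $K^{1/3}h+2K^{-1/6}M$. The same holds at every time in $[1,T]$, while $\sqrt v\,\pi(v)\le h$ for $v\le1$. Hence $M\le CK^{1/3}h+CK^{-1/6}M$, and a large $K$ gives $M\le Ch$.
\end{proof}

\begin{proof}[Proof of the lower bound]
By monotonicity, we may assume that $T\ge x^2$. Let $U_v=x/2-\beta(v)-S_v$ and $\tau=\inf\{v:U_v<0\}$. Since $x\ge2h$, it suffices to bound $\sP(\tau>T)$ from below.

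The reflection principle gives $\sP(\tau>v)\le Cx/\sqrt v$. So $\sE\beta(\tau)\le C(hx^2)^{1/3}\le x/4$ if $K_0$ is large. As $U_\tau\le0$, optional stopping yields
\[
 \sE[U_T;\tau>T]\ge x/2-\sE\beta(\tau)\ge x/4 .
\]
With $x'=\lceil x\rceil$, the reflection principle also gives
\[
 \sE[U_T^2;\tau>T]\le\sE\Bigl[(x'-S_T)^2;\sup_{[0,T]}S<x'\Bigr]=\sE\bigl[(x'-S_T)|x'-S_T|\bigr]\le Cx\sqrt T .
\]
By Cauchy--Schwarz, $\sP(\tau>T)\ge cx/\sqrt T$.
\end{proof}

\end{document}
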